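\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lm}[thm]{LEMMA}
\newtheorem{prop}[thm]{PROPOSITION}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\SN}{\mathcal S_N}
\newcommand{\vv}{\mathbf v}
\newcommand{\G}{\mathcal G}
\newcommand{\W}{\mathcal W}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\Nn}{\mathcal N}
\newcommand{\Ex}{\mathbb E}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{CUTOFF FOR THE KAC MODEL WITH HARD SPHERE COLLISIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Kac's gas of $N$ identical hard spheres in three dimensions reaches equilibrium
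abruptly, in total variation, at time $\sqrt{\pi/8}\,\log N$.
\end{abstract}

\medskip
\leftline{\footnotesize\qquad Mathematics subject classification numbers: 60J25, 82C40}
\leftline{\footnotesize\qquad Key Words: cutoff, mixing time, entropy, spectral gap, kinetic theory}

\section{Introduction}

A dilute gas forgets its initial state through collisions. The Boltzmann equation describes how
this happens for the velocity of a typical molecule. It does not say when the joint law of all $N$
velocities becomes indistinguishable from the equilibrium ensemble. Kac \cite{K56,K59} replaced
the Newtonian dynamics by a Markov process of random binary collisions, and asked how fast this
process relaxes when $N$ is large.

Kac conjectured a spectral gap that is uniform in $N$. For collision rates that do not depend on the
velocities this was proved by Janvresse \cite{J01}, and the gap was computed in \cite{CCL03,Ma}.
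Carlen, Carvalho and Loss proved the conjecture for hard spheres, first for a one dimensional
model \cite{CCL14} and then for the physical collisions in three dimensions \cite{CCL20}.
A gap does not determine the time needed to reach equilibrium. It gives a time of order $N$ for
chaotic data, whose $L^2$ norms are exponentially large, and it says nothing about a deterministic
initial state. Entropy production does not give the answer either: for Kac's original walk the best
constant is of order $1/N$ \cite{V,Ei,GWX}. Mischler and Mouhot \cite{MM} proved relaxation
uniformly in $N$ for hard spheres, but in distances normalized by $N$, which do not see a small
number of exceptional particles.

Convergence in total variation has been studied for Kac's original walk, which has scalar
velocities and constant rates. After the polynomial bounds of \cite{DS,Ji}, Pillai and Smith
\cite{PS} showed that it mixes in order $N\log N$ collisions. Jain and Mizgerd \cite{JM} recently
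proved a {\em cutoff}, that is, an abrupt drop of the distance from $1$ to $0$, when one particle
initially has all the energy. They conjecture the same upper bound for every starting point.
Cutoff in a Wasserstein distance is known for related exchange models \cite{CQS}. In all these
models the colliding pairs can be chosen in advance, independently of the velocities. This is not
possible for hard spheres.

Here we determine the mixing time of the physical model, with three dimensional velocities,
conservation of energy and momentum, and hard sphere rates. There is a cutoff at an explicit time,
which is the same for the worst initial state as for a typical one.

\subsection{The Kac process}

The state space is the sphere
$$\SN=\Big\{\vv=(v_1,\dots,v_N)\in(\R^3)^N\ :\ \sum_j v_j=0,\quad \sum_j|v_j|^2=3N\Big\}\ ,$$
with uniform probability measure $\sigma$. A collision replaces two velocities $v,w$ by
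$$v'=\frac{v+w}2+\frac{|v-w|}2\,n\ ,\qquad w'=\frac{v+w}2-\frac{|v-w|}2\,n\ ,$$
where $n$ is uniform on $S^2$. In the Kac process $V(t)$, the pair $\{i,j\}$ collides at rate
$|v_i-v_j|/N$. If $E_{ij}F$ is the average of $F$ over the outcomes of this collision, the generator is
\begin{equation}\label{gen}
LF=\frac1N\sum_{i<j}|v_i-v_j|\,(E_{ij}F-F)\ .
\end{equation}
It is self adjoint on $L^2(\sigma)$. The main theorem of \cite{CCL20}, which we shall use, says that
there is a $\Delta>0$ such that
\begin{equation}\label{gap}
-\langle F,LF\rangle\ \ge\ \Delta\,{\rm Var}_\sigma(F)\qquad\text{for all $N\ge2$ and all }F\in L^2(\sigma)\ .
\end{equation}

The particles are identical. As in \cite{K56,CCL14}, we therefore work in the symmetric sector, and define
$$d_N(\vv,t)=\sup_A\big|\,\mathbb P_\vv\{V(t)\in A\}-\sigma(A)\big|\ ,$$
where $A$ runs over all Borel sets that are invariant under permutations of the particles. This
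quantity is non-increasing in $t$. Its supremum over $\vv$ is the largest total variation distance
from $\sigma$, at time $t$, of a solution of Kac's master equation whose initial datum is a symmetric
probability measure.

Let $M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$. The equilibrium collision frequency
$\nu(v)=\int|v-w|M(w)\dd w$ is convex and radial, so its minimum is
$$\nu_0=\nu(0)=\sqrt{8/\pi}\ .$$

\begin{thm}\label{main}
Let $t_N=\nu_0^{-1}\log N=\sqrt{\pi/8}\,\log N$. For every $\theta\in(0,1)$,
\begin{equation}\label{upper}
\lim_{N\to\infty}\ \sup_{\vv\in\SN}d_N\big(\vv,\,t_N+(\log N)^\theta\big)=0\ .
\end{equation}
Moreover, there are sets $\mathcal T_N\subset\SN$ with $\sigma(\mathcal T_N)\to1$ such that
\begin{equation}\label{lower}
\lim_{N\to\infty}\ \inf_{\vv\in\mathcal T_N}d_N\big(\vv,\,t_N-(\log N)^\theta\big)=1\ .
\end{equation}
\end{thm}

\begin{remark}
After a short initial phase the total collision rate is $(1+o(1))N\nu_0/\sqrt2$; see
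Proposition~\ref{good}. The cutoff thus occurs after $(1+o(1))N\log N/\sqrt2$ collisions.
We do not determine the exact width of the window, and we do not treat labelled particles.
\end{remark}

\subsection{Relation to the Boltzmann equation}

The gas can remember its initial state in two ways. Some particles may never have collided, and
slow ones manage this until time $\nu_0^{-1}\log N$. Also, the bulk of the gas carries a distortion of
size $e^{-\Lambda t}$, where $\Lambda$ is the gap of the linearized Boltzmann operator. This
distortion is visible above the fluctuations, of size $N^{-1/2}$, until time $(2\Lambda)^{-1}\log N$.
Theorem~\ref{main} therefore depends on a comparison of $\Lambda$ with $\nu_0/2$.

Let $\mathfrak m$ be the law of $(v,w,v',w')$ when $v$ and $w$ are independent with density $M$. It
is invariant under the exchanges $v\leftrightarrow w$, $v'\leftrightarrow w'$ and
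$(v,w)\leftrightarrow(v',w')$. Put
$$\E(b)=\frac14\int|v-w|\,\big(b(v)+b(w)-b(v')-b(w')\big)^2\dd\mathfrak m\ .$$
Then $\Lambda$ is the infimum of $\E(b)$ over the $b\in L^2(\nu M)$ that have norm one in $L^2(M)$
and are orthogonal there to the collision invariants $1$, $v$ and $|v|^2$.

\begin{thm}\label{lin}
$\Lambda\ge\sqrt{2/3}$. In particular, $\Lambda>\sqrt{2/\pi}=\nu_0/2$.
\end{thm}

The first explicit lower bound on $\Lambda$ is due to Baranger and Mouhot \cite{BM}. It lies far below
$\nu_0/2$. The trial function $|v|^4-10|v|^2+15$ gives $\Lambda\le32/(15\sqrt\pi)<1.21$, to be compared with
$\sqrt{2/3}>0.81$.

We use Theorem~\ref{lin} through a nonlinear consequence. Define
$$\Phi(x,y)=x\log\frac xy-x+y\ ,\qquad\Phi(x)=\Phi(x,1)\ ,\qquad\Psi(x,y)=(x-y)\log\frac xy\ ,$$
and note that $\Psi(x,y)\ge\Phi(x,y)\ge(\sqrt x-\sqrt y)^2$. The relative entropy and the entropy
production of a probability density $f=\rho M$ on $\R^3$ are
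$$h(f)=\int\Phi(\rho)M\ ,\qquad
\D(f)=\frac14\int|v-w|\,\Psi\big(\rho(v)\rho(w),\rho(v')\rho(w')\big)\dd\mathfrak m\ .$$
We also put $q(f)=|\int vf|^2+(\int|v|^2f-3)^2$.

\begin{thm}\label{ep}
There are constants $a\ge5$ and $c,C,\varepsilon_0>0$ with the following property. Let $f=\rho M$ be a
probability density with $\log\rho$ bounded, and let $Z(f)=\int e^{a|v|}f$. If
$Z(f)h(f)\le\varepsilon_0$, then
$$\D(f)\ \ge\ \big(\nu_0-Ch(f)^c\big)\,h(f)-Cq(f)\ .$$
\end{thm}

The constants do not depend on the bound for $\log\rho$. Polynomial moments would not suffice
\cite{BC}; see \cite{DMV} for a survey, and for the proposal to use exponential moments.

\medskip

The proof of \eqref{upper} has two main parts. In the first, we smooth the initial state on a very
small scale and follow the entropy $H_k$ of $k$ of the particles. Collisions among these $k$
particles can only lower $H_k$. Their collisions with the other particles are described by
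Theorem~\ref{ep}, applied to a conditional density. The error caused by correlations is controlled by a conditional mutual
information, and this is the second difference of $H_k$ in $k$. We obtain a closed system of
inequalities that obeys a maximum principle. Hierarchies of marginal entropies were used by Lacker
\cite{La} for propagation of chaos. The use of conditioning to weaken correlations is familiar from
\cite{LY,RT}.

In the second part, we show that at the cutoff time the smoothing makes no difference. A small change in the initial state is
compensated by changing the collision parameters, in the spirit of \cite{Bi,PS2}. The point is to do this without losing
time. It leads to a rigidity problem for the graph of collisions, which we solve with a process of three
colors.

The paper is arranged as follows. Section 2 treats the initial phase of the evolution and proves
\eqref{lower}. Section 3 contains the hierarchy. Section 4 removes the smoothing and
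proves \eqref{upper}. Theorems~\ref{lin} and~\ref{ep} are proved in Section 5, and two entropy
inequalities on spheres are proved in Section 6.

\section{The initial phase and the lower bound}

Fix $\theta\in(0,1/2)$, let $N$ be large, and put
$$\ell=\log N\ ,\qquad t_0=\ell^\theta\ ,\qquad T=t_N+4t_0\le\ell\ ,\qquad\delta=e^{-\ell^6}\ .$$
We prove \eqref{upper} at time $T$ and \eqref{lower} at time $t_N-\ell^{2\theta}$. This is enough,
since $\theta$ is arbitrary. Constants $c,C>0$ do not depend on $N$ or on the initial state.
An event holds {\em with high probability} if its probability tends to $1$ uniformly in the initial state.

\subsection{Some facts about collisions}

Write $u=v-w$ and $\hat u=u/|u|$, and let $\langle\,\cdot\,\rangle$ denote the average over the outcome of a collision.
Since $2|v'|^2=|v|^2+|w|^2+|u|\,(v+w)\cdot n$, we have:
\begin{equation}\label{unif}
\text{$|v'|^2$ is uniform on the centered subinterval of $[0,|v|^2+|w|^2]$ of length $|v+w||v-w|$.}
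\end{equation}
The same holds for $|w'|^2$. One may also write $v'=v-(u\cdot\omega)\omega$ and $w'=w+(u\cdot\omega)\omega$,
where $\omega$ has density $2|\hat u\cdot\omega|$ with respect to the uniform probability measure on
$S^2$. Applied to particles $i$ and $j$, this is an orthogonal reflection $R_{ij\omega}$ of $\R^{3N}$, and
\begin{equation}\label{refl}
LF(\vv)=\frac2N\sum_{i<j}\int_{S^2}|(v_i-v_j)\cdot\omega|\,\big(F(R_{ij\omega}\vv)-F(\vv)\big)\dd\omega\ .
\end{equation}
In this description $v'=v+r\omega$ with $r=(w-v)\cdot\omega$. If $w$ has density $M$, then $r$ has a bounded
density, and polar coordinates give, for Borel sets $X\subset\R^3$,
\begin{equation}\label{kernel}
\int|v-w|\,\langle\one_X(v')\rangle M(w)\dd w\le C\int_X\frac{{\rm d}v'}{|v-v'|}\le C|X|^{2/3}\ .
\end{equation}

In the state $\vv$, particle $i$ collides at rate $\nu_\vv(v_i)$, where
$\nu_\vv(x)=\frac1N\sum_j|x-v_j|$. By Jensen's inequality $\nu_\vv(x)\ge|x|$, and the total jump rate
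is at most $2N$. Let $m_p(\vv)=\frac1N\sum_j|v_j|^p$. The next lemma is known \cite{MM,No}.

\begin{lm}\label{mom}
For every $p\ge4$ there is a $C_p$ such that $\Ex_\vv\, m_p(V(t))\le C_p$ for all $N$, $\vv$ and $t\ge1$.
\end{lm}

\begin{proof}
Let $x\ge y$ be the speeds before a collision. By \eqref{unif} and convexity,
$$\langle|v'|^p+|w'|^p\rangle\le\frac4{p+2}(x^2+y^2)^{p/2}\le\frac34x^p+C_py^p\ .$$
Since $|u|\le2x$ and $\nu_\vv(v_i)\ge|v_i|$, we get
$Lm_p\le-\frac14m_{p+1}+C_pm_1m_p\le-\frac14m_p^{1+1/p}+2C_pm_p$. Take expectations, use Jensen's
inequality, and integrate in time.
\end{proof}

\subsection{A rough bound on the entropy production}

For a probability density $F$ on $\SN$ that is bounded above and away from zero, let
$$H(F)=\int F\log F\dd\sigma\ ,\qquad D(F)=-\int LF\,\log F\dd\sigma\ .$$
If $F$ is symmetric, then
\begin{equation}\label{Dlow}
D(F)=\frac{N-1}2\int|v_1-v_2|\,\Psi(F,E_{12}F)\dd\sigma\ge\frac{N-1}2\int|v_1-v_2|\,\Phi(F,E_{12}F)\dd\sigma\ .
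\end{equation}
For a set $A$ of particles, let $E_A$ be the conditional expectation under $\sigma$ given
$(v_j)_{j\notin A}$, and let $U_A=\sum_{j\in A}|v_j-\bar v_A|^2$, where $\bar v_A$ is the mean velocity
in $A$. Thus $E_A$ is the average over a sphere of dimension $3|A|-4$ and radius $\sqrt{U_A}$.
The following lemma is proved in Section 6.

\begin{lm}\label{sphere}
If $|A|=n\ge3$, then
\begin{equation}\label{triples}
\int\Phi(F,E_AF)\dd\sigma\le\frac C{n^2}\sum_{\tau\subset A,\ |\tau|=3}\ \int\Big(1+\frac{nU_\tau}{U_A}\Big)\Phi(F,E_\tau F)\dd\sigma\ .
\end{equation}
If $|\tau|=3$, then
\begin{equation}\label{pairs}
\sqrt{U_\tau}\ E_\tau\Phi(F,E_\tau F)\le C\sum_{\{i,j\}\subset\tau}E_\tau\big[\,|v_i-v_j|\,\Phi(F,E_{ij}F)\big]\ .
\end{equation}
\end{lm}

Write $U=U_{123}$ and $E=E_{123}$. For $1\le R\le\ell$ let
$$\Omega_R=\Big\{|v_1|^2+|v_2|^2+|v_3|^2>R^2\Big\}\cup\Big\{\frac1N\sum_{j\ge4}|v_j|^4>R^2\Big\}\ .$$
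This set is determined by $(v_j)_{j\ge4}$.

\begin{lm}\label{rough}
If $F$ is symmetric, then
$$\int(1+U)\Phi(F,EF)\dd\sigma\le\frac{CR}N\,D(F)+\int_{\Omega_R}(1+U)\Phi(F,EF)\dd\sigma\ .$$
\end{lm}

\begin{proof}
By \eqref{pairs} and \eqref{Dlow}, $\int\sqrt U\,\Phi(F,EF)\dd\sigma\le CD(F)/N$. Off $\Omega_R$ we
have $U\le R\sqrt U$, so it remains to treat the weight $1$.

Off $\Omega_R$ we also have $m_4\le2R^2$, and hence $m_1\ge m_2^{3/2}m_4^{-1/2}\ge1/R$. Since
$\nu_\vv(x)\ge\max(|x|,m_1-|x|)\ge m_1/2$, the average of $\sqrt{U_{12j}}$ over $j\ge3$ is at least
$c\,\nu_\vv(v_1)\ge c/(2R)$ there. By \eqref{pairs}, the bound $|v_1-v_2|^2\le2U$, and symmetry,
$$\int_{\Omega_R^c}\Phi(F,EF)\le C\int_{\Omega_R^c}\Phi(F,E_{12}F)\le CR\int\sqrt U\,\Phi(F,E_{12}F)\le CR\int\sqrt U\,\Phi(F,EF)\ .$$
The last step holds because the mean of $F$ minimizes the mean of $\Phi(F,y)$ over constants $y$.
\end{proof}

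We now smooth the initial state $\vv$. Normalize the function $(\delta-{\rm dist}(\vv,\cdot))_+$ to be a
probability density, and average it over permutations. Let $F_0$ be $1-1/N$ times the result, plus $1/N$.
Let $F_t=e^{tL}F_0$. Then
\begin{equation}\label{apriori}
\frac1N\le F_t\le e^{4N\ell^6}\qquad\text{and}\qquad\int|\nabla F_t|\dd\sigma\le\frac{CN}\delta+CNt\ .
\end{equation}
At $t=0$ these bounds hold because the volume of a geodesic ball of radius $r$, divided by $r^{3N-4}$,
decreases with $r$. The first bound is propagated by the maximum principle. For the second,
differentiate \eqref{refl}. The reflections are isometries and the rates are Lipschitz, so
$$\partial_t|\nabla F_t|\le L|\nabla F_t|+\frac CN\sum_{i<j}\int(F_t+F_t\circ R_{ij\omega})\dd\omega\ .$$

\begin{lm}\label{burn}
For every $p$, and all large $N$, $H(F_{t_0})\le N\ell^{-p}$.
\end{lm}

\begin{proof}
Let $F=F_t$ with $1\le t\le t_0$. Use Jensen's inequality and the Sobolev embedding
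$W^{1,1}\subset L^{5/4}$ on a five dimensional sphere of radius at most $\sqrt{3N}$. With
$\log x\le3\ell^6+xe^{-3\ell^6}$, they give
$$E\Phi(F,EF)\le5\,EF\,\log\Big(C+C\sqrt N\,\frac{E|\nabla F|}{EF}\Big)\le15\ell^6EF+Ce^{-3\ell^6}\big(EF+\sqrt N\,E|\nabla F|\big)\ .$$
Take $R=\ell^{\theta/2}$. By Lemma~\ref{mom}, $\int_{\Omega_R}(1+U)F\dd\sigma$ is smaller than any
power of $1/\ell$. By \eqref{apriori}, so is the last term in Lemma~\ref{rough}. Now \eqref{triples},
with $A=\{1,\dots,N\}$, gives
$$H(F_t)\le C\ell^{\theta/2}D(F_t)+N\ell^{-p-1}\ .$$
Since $\frac{\rm d}{{\rm d}t}H(F_t)=-D(F_t)$ and $H(F_1)\le4N\ell^6$, the lemma follows.
\end{proof}

\subsection{The good set}

Let $\W(\vv)$ be the supremum of $|\frac1N\sum_j\phi(v_j)-\int\phi M|$ over $1$-Lipschitz functions
$\phi$. With $a$ as in Theorem~\ref{ep}, define
$$\mathcal T_N=\{\W\le\ell^{-30}\}\ ,\qquad\G=\mathcal T_N\cap\Big\{\frac1N\sum_je^{a|v_j|}\le2\ell^2\Big\}\ .$$
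If $\vv\in\G$, then
\begin{equation}\label{onG}
\max_j|v_j|\le\ell/4\ ,\qquad|\nu_\vv-\nu|\le\ell^{-30}\ ,\qquad\#\{j:{\rm dist}(v_j,\mathcal L)\le r\}\le Cr^2N
\end{equation}
for every line $\mathcal L\subset\R^3$ and every $r\ge\ell^{-10}$.

The measure $\sigma$ is obtained by centering and rescaling $N$ independent samples from $M$, so
$\int\W\dd\sigma\le CN^{-1/3}$ by \cite{FG}. Since $\W$ is $N^{-1/2}$-Lipschitz, concentration on the
sphere gives
\begin{equation}\label{conc}
\sigma\{\W>\ell^{-30}/2\}\le\exp(-cN\ell^{-60})\ .
\end{equation}

\begin{prop}\label{good}
With high probability, $V(t)\in\G$ for all $t\in[2t_0,\ell]$.
\end{prop}

\begin{proof}
The stationary process visits the set in \eqref{conc} during a time $\ell$ with probability at most
$(1+2N\ell)\exp(-cN\ell^{-60})$. The process started from $F_{t_0}$ has relative entropy at most
$N\ell^{-61}$ with respect to the stationary one. By the entropy inequality
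$P(A)\le(H(P|Q)+\log2)/\log(1/Q(A))$, it avoids that set with high probability.

By \eqref{refl}, two processes started at distance at most $\delta$ can be coupled so that they use the same
reflections, and keep their distance, until a failure which occurs at rate at most $2N\delta$. Since $\W$ is
symmetric, the process started at $\vv$ stays in $\mathcal T_N$ during $[t_0,\ell]$ with high probability.

For the exponential moment we use a time dependent weight, as in \cite{ACGM}. For $t\ge t_0$ put
$$b=\min\big(a,(t-t_0)/2\big)\ ,\qquad Z=\frac1N\sum_j\cosh(b|v_j|)\ ,\qquad Y=\frac1N\sum_j|v_j|\cosh(b|v_j|)\ .$$
Then $\partial_tZ\le Y/2$. Let $x\ge y$ be the speeds before a collision, and let
$z=\sqrt{x^2+y^2}\le x+y/2$. The function $\cosh(b\sqrt{\,\cdot\,})$ is convex. So for any $C_0\ge1$,
\eqref{unif} gives
$$|u|\,\langle\cosh(b|v'|)+\cosh(b|w'|)\rangle\le6z\,\frac{\sinh bz}{bz}\le6z\cosh C_0+\frac9{C_0}\,x\cosh(bx)\,e^{by/2}\ ,$$
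as one sees by separating the cases $bz\le C_0$ and $bz>C_0$. Hence
$$LZ\le C\cosh C_0+\frac9{C_0}\,Y\cdot\frac1N\sum_je^{b|v_j|/2}-Y\ .$$
We have $e^{b|v|/2}\le\min(e^{a|v|/2},\ell^2)+\ell^{-2}e^{b|v|}$. Therefore the last average is bounded by a
constant as long as $\vv\in\mathcal T_N$ and $Z\le\ell^2$. Choosing $C_0$ large, we get
$(\partial_t+L)Z\le C$ in this region. Since $Z=1$ at time $t_0$, the probability that $Z$ exceeds $\ell^2$
before time $\ell$, and before $V$ leaves $\mathcal T_N$, is at most $C/\ell$.
\end{proof}

\begin{proof}[Proof of \eqref{lower}]
By \eqref{conc}, $\sigma(\mathcal T_N)\to1$. If $\vv\in\mathcal T_N$, at least $cN\ell^{-3}$ particles have
speed at most $1/\ell$. Let $n(t)$ be the number of these that have not collided by time $t$. Stop when
$n\le\ell^2$, or when $V$ is outside $\G$ at some time $t\ge2t_0$. Until then each of these particles collides at rate at
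most $\beta(t)$, where $\beta=2$ before time $2t_0$ and $\beta=\nu_0+2/\ell$ afterwards.

The jumps of $n$ have size $1$ or $2$. So $\log n$ has drift at least $-\beta(1+C\ell^{-2})$, and the
variance of its martingale part grows at rate at most $C\ell^{-2}$. With high probability, therefore,
$\log n(t)\ge\ell-\nu_0t-Ct_0$ for all $t\le\ell$ up to the stopping time. For $t\le t_N-\ell^{2\theta}$
the right side exceeds $2\log\ell$. By Proposition~\ref{good}, with high probability some velocity at time
$t_N-\ell^{2\theta}$ still belongs to the finite set $\{v_1,\dots,v_N\}$. This event is symmetric and has
$\sigma$-measure zero.
\end{proof}

\section{The hierarchy}

In this section we prove the upper bound for the smoothed initial data.

\begin{prop}\label{smooth}
$\int|F_T-1|\dd\sigma\to0$, uniformly in $\vv$.
\end{prop}

\subsection{Truncation}

Let $K=N\ell^{-p}$, where $p\ge9$ is a large constant. Put
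$$G_0=(1-1/\ell)\,F_{2t_0}\,\one\{F_{2t_0}\le e^K\}\,\one_\G\ ,$$
and let $G_t$, $0\le t\le t_N+t_0$, be the density of the process started from $G_0$ and killed when it leaves
$\G$. Then $G_t$ is symmetric, $G_t\le\min(F_{2t_0+t},e^K)$, and
$$\partial_tG_t=LG_t-J_t\ ,\qquad J_t=\one_{\G^c}LG_t\ge0\ .$$
The missing mass $\kappa_t=1-\int G_t\dd\sigma$ satisfies $\kappa_t'=\int J_t\dd\sigma$. By
Lemma~\ref{burn}, used with $p+1$, and Proposition~\ref{good},
\begin{equation}\label{kappa}
1/\ell\le\kappa_t=o(1)\ .
\end{equation}

The generator \eqref{gen} makes sense on all of $\R^{3N}$, and is reversible for $M^{\otimes N}$. We restore the missing
mass as a Gaussian:
$$\mu_t=G_t\,\sigma+\kappa_t\,M^{\otimes N}\ .$$
For $0\le k\le N-2$, let $r_k$ and $s_k$ be the densities of $(v_1,\dots,v_k)$ with respect to
$M^{\otimes k}$, under $\mu_t$ and under $\sigma$ respectively. Define
$$H_k(t)=\int r_k\log r_k\dd M^{\otimes k}\ .$$

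Throughout this section $m=N-k$. The total momentum $P$ and the sum $Q$ of the squared speeds of $m$ independent
Maxwellian particles have the joint density
$$\pi_m(P,Q)=(2\pi m)^{-3/2}e^{-|P|^2/2m}\,\chi_{3m-3}(Q-|P|^2/m)\ ,$$
where $\chi_d$ is the chi-square density with $d$ degrees of freedom. We have $s_k=\pi_m(P,Q)/\pi_N(0,3N)$, with
$P,Q$ evaluated on the last $m$ particles. Let $q_m=|P/m|^2+(Q/m-3)^2$. Stirling's formula gives
\begin{equation}\label{sk}
s_k\le CN^2\ ,\qquad\text{and}\qquad-\log s_k\le C+Cm\,q_m\quad\text{if $q_m\le1/4$ and $m$ is large.}
\end{equation}
It follows that $1/\ell\le r_k\le CN^2e^K$, and so
\begin{equation}\label{ratio}
|\log(r_k/r_j)|\le2K\qquad\text{for all }j,k\le N-2\ .
\end{equation}
We shall also use
\begin{equation}\label{qm}
\int q_m\dd\mu_t\le C/m\ .
\end{equation}
To see this, expand the squares. The diagonal terms are bounded by Lemma~\ref{mom}. The cross terms vanish for the
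Gaussian part. They are non-positive for $G_t\sigma$, because it is symmetric and
$\sum_jv_j=0$ and $\sum_j(|v_j|^2-3)=0$ on $\SN$.

\subsection{A closed system of inequalities}

Let $m_0=\lceil N/\ell^2\rceil$ and $k_*=N-m_0$.

\begin{lm}\label{hier}
Put $\nu_*=\nu_0-2/\ell$ and $B=N\ell^{-5}$. If $p$ is large enough, then for $1\le k<k_*$,
\begin{equation}\label{hiereq}
H_k'\le\frac{km}N\Big[-\nu_*(H_k-H_{k-1})+B\,(H_{k+1}-2H_k+H_{k-1})+\frac{C_1}m\Big]+\kappa_t'\log\ell\ ,
\end{equation}
where $C_1$ is a constant.
\end{lm}

\begin{proof}
Since $\log r_k\ge-\log\ell$ and $\int\log r_k\dd M^{\otimes k}\le0$, we have
$$H_k'\le\int L\log r_k\dd\mu_t+\kappa_t'\log\ell\ .$$
Pairs within $\{1,\dots,k\}$ make a non-positive contribution to the integral, and pairs within the
complement make none. The remaining $km$ pairs contribute equally.

Condition $\mu_t$ on $v_1,\dots,v_{k-1}$, and let $\Ex$ be the expectation over these variables. Let $g$ be the
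conditional density of $(v_k,v_{k+1})$. Both its marginals equal $f=\rho M$, where
$\rho=r_k/r_{k-1}$. Let $h=h(f)$, and let $I$ be the entropy of $g$ relative to $f\otimes f$. By the chain rule,
$$\Ex h=H_k-H_{k-1}\ ,\qquad\Ex I=H_{k+1}-2H_k+H_{k-1}\ .$$
With $\psi(v,w)=|v-w|\,\langle\log\rho(v')-\log\rho(v)\rangle$, we have shown that
$$H_k'\le\frac{km}N\ \Ex\int\psi g+\kappa_t'\log\ell\ .$$
By Jensen's inequality and \eqref{qm}, $\Ex q(f)\le C/m$. It is therefore enough to prove that almost surely
\begin{equation}\label{pairest}
\int\psi g\le-\nu_*h+C\ell^3K\,I+Cq(f)+CN^{-3}\ .
\end{equation}

By \eqref{ratio}, the conditional law of $v_k,\dots,v_{N-2}$ has relative entropy at most $2K$.
Superadditivity gives
$$h\le2K/(m-1)\le2\ell^{2-p}\ .$$
The conditional law is a convex combination of a Gaussian law and a symmetric law carried by $\G$.
Hence $Z(f)\le C+2\ell^2N/m\le C\ell^4$.

Next we remove the small values of $\rho$. Let $\alpha=N^{-6}$, $\tilde\rho=(1-\alpha)\rho+\alpha$ and
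$\tilde f=\tilde\rho M$. Define $\tilde\psi$ from $\tilde\rho$ as $\psi$ was defined from $\rho$, and let
$\hat\psi=\tilde\psi\,\one\{|v|,|w|\le\ell\}$. Both $|\psi|$ and $|\tilde\psi|$ are at most $4K|v-w|$. Since $a\ge5$, the
region $\max(|v|,|w|)>\ell$ contributes at most $N^{-3}$ to their integrals against $g$ or
$\tilde f\otimes\tilde f$. In the remaining region,
$\psi-\tilde\psi\le2\ell(2\alpha+\alpha/\rho(v))$, and the integral of this bound against $g$ is at most $6\ell\alpha$. Also,
$|\int\hat\psi\,(f\otimes f-\tilde f\otimes\tilde f)|\le C\ell K\alpha$. Finally,
$\int\tilde\psi\,\tilde f\otimes\tilde f=-\D(\tilde f)$ by the symmetries of $\mathfrak m$. Altogether,
$$\int\psi g\le-\D(\tilde f)+\int\hat\psi\,(g-f\otimes f)+CN^{-3}\ .$$
We have $q(\tilde f)\le q(f)$. Also $h-N^{-3}\le h(\tilde f)\le h$, since the entropy of a mixture differs from the mixture of the
entropies by at most the Shannon entropy of the weights. If $p$ is large enough,
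Theorem~\ref{ep} applies to $\tilde f$ and gives
$$\D(\tilde f)\ge(\nu_0-1/\ell)\,h-Cq(f)-CN^{-3}\ .$$

It remains to estimate the effect of the correlations. For $x\ge0$ and $\alpha\le y\le e^{2K}$,
\begin{equation}\label{xy}
x\log^2y\le CK\big(\Phi(x)+\Phi(y)\big)\ .
\end{equation}
Indeed, if $x\le2$, use $\log^2y\le C\ell^2\Phi(y)$. If $x>2$ and $y\le1$, use $x\le C\Phi(x)$ and $\log^2y\le36\ell^2$. If $x>2$ and
$y>1$, the left side is at most $2Kz\log z\le CK\Phi(z)$, where $z=\max(x,y)$.

Let $(v,w)$ have law $g$ or $f\otimes f$. A collision preserves $M\otimes M$, so the laws of $v$ and of $v'$ have
relative entropy at most $2h+I$. By \eqref{xy}, $\int\hat\psi^2(g+f\otimes f)\le C\ell^2K(h+I)$. Since
$\int(\sqrt g-\sqrt{f\otimes f})^2\le I$, the Schwarz inequality gives
$$\int\hat\psi\,(g-f\otimes f)\le C\ell\sqrt{KI(h+I)}\le h/\ell+C\ell^3KI\ .$$
This proves \eqref{pairest}.
\end{proof}

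\begin{lm}\label{marg}
For $k=N-2m_0$, we have $H_k(t)\le N\ell^2e^{-(\nu_0-3/\ell)t}+C\log\ell$.
\end{lm}

\begin{proof}
The coefficients of $H_{k\pm1}$ in \eqref{hiereq} are non-negative, so the system has a comparison principle.
We claim that
$$\overline H_k(t)=Ne^{-(\nu_0-3/\ell)t}\,\frac km+C_1\log\frac Nm+2K\Big(1+\frac{\nu_*}B\Big)^{k-k_*}+\kappa_t\log\ell$$
is a supersolution. Write $\mathcal AH_k$ for the linear part of the right side of \eqref{hiereq}.
Since $B/m\le\ell^{-3}$,
$$\mathcal A\,\frac km=-\Big(\nu_*-\frac{2B}{m-1}\Big)\frac k{m+1}\le-\Big(\nu_0-\frac3\ell\Big)\frac km\ ,$$
$$\mathcal A\log\frac Nm\le\frac{km}N\Big(-\frac{\nu_*}{m+1}+\frac B{m^2-1}\Big)\le-\frac{km}N\cdot\frac1m\ .$$
The last two terms of $\overline H_k$ are annihilated by $\mathcal A$. This proves the claim.

At the two ends, $H_0=0\le\overline H_0$ and $H_{k_*}\le2K\le\overline H_{k_*}$. Initially
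$H_k\le k\le\overline H_k$ for $k<k_*$, because $h\le1$ in the previous proof. Hence $H_k\le\overline H_k$.
For $k=N-2m_0$, the third term of $\overline H_k$ is at most $2Ke^{-\ell^3}$.
\end{proof}

\subsection{From the marginal to the whole system}

The hierarchy is slow when $k$ is close to $N$. For the last $2m_0$ particles we use the rough bound of Section 2.
It loses a factor $\ell$, but the fraction of particles involved is only of order $\ell^{-2}$.

\begin{proof}[Proof of Proposition~\ref{smooth}]
Let $m=2m_0$ and $k=N-m$, and let $A$ consist of the last $m$ particles. The function $\hat F=G_t+\kappa_t$ is a
probability density on $\SN$. As in Lemma~\ref{hier},
\begin{equation}\label{top1}
\frac{\rm d}{{\rm d}t}H(\hat F)\le-D(\hat F)+\kappa_t'\log\ell\ .
\end{equation}
We estimate the two terms in
$$H(\hat F)=\int\Phi(\hat F,E_A\hat F)\dd\sigma+H(E_A\hat F)\ .$$

Under $\hat F\sigma$, all speeds are at most $\ell/4$, except with probability $Ne^{-c\ell^2}$. Hence $\Omega_\ell$ has
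probability at most $N^{-10}$. By Hoeffding's inequality for sampling without replacement \cite{Ho}, so has
$\mathcal B=\{q_m>1/4\}$. If a set $X$ is determined by the particles outside a triple $\tau$, then
$\int_X\Phi(\hat F,E_\tau\hat F)\le2K\int_X\hat F$. Off $\mathcal B$ we have $U_A\ge m$, and always $U_\tau\le U_A$ for $\tau\subset A$.
Thus \eqref{triples} and Lemma~\ref{rough}, with $R=\ell$, give
$$\int\Phi(\hat F,E_A\hat F)\dd\sigma\le\frac{Cm\ell}N\,D(\hat F)+1\le\frac12D(\hat F)+1\ .$$

By convexity, $H(E_A\hat F)\le\int G_t\log E_AG_t\dd\sigma+1$. Off $\mathcal B$ we use $s_kE_AG_t\le r_k$,
\eqref{sk} and \eqref{qm}. On $\mathcal B$ we use $G_t\le e^K$. This gives
$$H(E_A\hat F)\le\int\log_+r_k\dd\mu_t+C\le H_k+C\ .$$

Therefore $D(\hat F)\ge2(H(\hat F)-H_k-C)$. Initially $H(\hat F)\le N$. Since $2>\nu_0$,
\eqref{top1} and Lemma~\ref{marg} yield
$$H(\hat F)\le CN\ell^2e^{-(\nu_0-3/\ell)t}+C\log\ell\ .$$
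At $t=t_N+t_0$ this is at most $C\log\ell$. The part of $\hat F$ on which
$\hat F>\exp(\ell^{\theta/2})$ then has mass $o(1)$. By \eqref{kappa}, $F_{t_N+3t_0}$ is within $o(1)$ in $L^1$ of a
non-negative function bounded by $\exp(\ell^{\theta/2})$. By \eqref{gap}, a further time $t_0$ brings this function within
$\exp(\ell^{\theta/2}-\Delta\ell^\theta)$ of its mean.
\end{proof}

\section{Upper bound on $d_N$}

It remains to remove the smoothing.

\begin{prop}\label{cont}
The total variation distance between the laws of $V(T)$ for two initial states at distance at most $\delta$ tends to
zero, uniformly in the two states.
\end{prop}

\begin{proof}[Proof of \eqref{upper}]
By Proposition~\ref{cont}, $F_T\sigma$ is within $o(1)$ in total variation of the symmetrized law of $V(T)$ started at $\vv$.
By Proposition~\ref{smooth}, it is within $o(1)$ of $\sigma$.
\end{proof}

\subsection{Rigidity of the collision history}

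We realize the process by the reflections in \eqref{refl}. Then $V(t)=Q_t\vv$, where $Q_t$ is an orthogonal matrix that fixes the
constant vectors $(x,\dots,x)$. If $\lambda$ is tangent to $\SN$ at $\vv$, then $\lambda(t)=Q_t\lambda$ is tangent at $V(t)$.
Let $\hat u_{ij}(t)$ be the direction of $V_i(t)-V_j(t)$, and put
$$[\lambda]_{ij,t}=\big|(\lambda_i(t)-\lambda_j(t))\wedge\hat u_{ij}(t)\big|\ .$$
A collision of $i$ and $j$ does not change this quantity, since both vectors undergo the same reflection.
Let $\Sigma_t(\lambda)$ be the sum of $[\lambda]_{ij,t'}^2$ over all collisions $(i,j,t')$ with $t'\le t$. Put
$s=e^{-\ell^5}$.

\begin{lm}\label{rigid}
With high probability, $\Sigma_T(\lambda)\ge s|\lambda|^2$ for all tangent vectors $\lambda$.
\end{lm}

\begin{proof}
The ellipsoids $\K_t=\{\lambda:\Sigma_t(\lambda)+s|\lambda|^2\le2s\}$ decrease with $t$. We must show that $\K_T$
contains no unit vector. By Proposition~\ref{good}, we may stop the process if it is outside $\G$ at some time $t\ge2t_0$.
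We shall use the elementary inequality
\begin{equation}\label{angle}
|e|\,|d\wedge d'|\le|e\wedge d|+|e\wedge d'|\qquad\text{for $e\in\R^3$ and unit vectors $d,d'$.}
\end{equation}

\smallskip\noindent{\it Step 1: a large rigid cluster.}
This step is a quantitative form of the pinning argument for ranks of random matrices \cite{CO}.
Call a pair {\em loose} at time $t$ if $V_i=V_j$, or if $[\lambda]_{ij,t}>s^{1/4}$ for some
$\lambda\in\K_t$. When a loose pair collides, $\det(\Sigma_t+s)$ is multiplied by at least
$s^{1/2}/(2s)\ge s^{-1/3}$. The first $N^2$ collisions together multiply it by at most
$(1+2N^2/s)^{3N}\le s^{-4N}$. So at most $12N$ of them involve loose pairs, and the compensator of their number has mean at most $12N$.

With high probability there are fewer than $N^2$ collisions before time $T$. By Markov's inequality, with high probability
there is then a first time $t_1\in[2t_0,3t_0]$ at which
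$$\frac1{N^2}\sum_{\{i,j\}\ {\rm loose}}|V_i-V_j|\le t_0^{-1/2}\ .$$
By \eqref{onG}, only $o(N^2)$ pairs have $|V_i-V_j|\le t_0^{-1/4}$. So $o(N^2)$ pairs are loose at time $t_1$.
A positive fraction of all pairs have $|V_i-V_j|\ge1$, since $V(t_1)\in\mathcal T_N$. We can therefore choose such a pair $\{i,j\}$ which is not
loose, and for which $i$ and $j$ each have $o(N)$ loose partners.

For $\lambda\in\K_T$, choose $x\in\R^3$ and $y\in\R$ so that the vectors
$$e_l(t)=\lambda_l(t)-x-yV_l(t)\ ,\qquad1\le l\le N\ ,$$
satisfy $e_i(t_1)=0$ and $e_j(t_1)\perp\hat u_{ij}(t_1)$. Then $|e_j(t_1)|\le s^{1/4}$. The vector $e(t)$ evolves by the same
reflections as $\lambda(t)$, and it may replace $\lambda(t)$ in each of the brackets $[\lambda]$.

Color a particle $l$ {\em white} at time $t_1$ if $\{l,i\}$ and $\{l,j\}$ are not loose and $V_l$ is at distance more than
$\ell^{-10}$ from the line through $V_i$ and $V_j$. For such a particle
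$|\hat u_{li}\wedge\hat u_{lj}|\ge\ell^{-12}$, and \eqref{angle} gives $|e_l|\le Ns^{1/4}$. Color all other particles
{\em black}. By \eqref{onG} there are $o(N)$ of them.

\smallskip\noindent{\it Step 2: the evolution of the colors.}
After time $t_1$, each particle is white, gray or black, and each gray particle $l$ carries a unit vector $d_l$. Each particle
also carries a tolerance $\epsilon_l$, which initially is $Ns^{1/4}$. At a collision, both tolerances are replaced by $N^2\epsilon$,
where $\epsilon$ is the larger of the two. The colors change as follows.
\begin{enumerate}
\item[(i)] Two white particles stay white.
\item[(ii)] A white particle and a gray particle $l$ with $|d_l\wedge\hat u|\ge1/N$ both become white.
\item[(iii)] In any other collision with exactly one white particle, both become gray. The formerly white one receives the
direction $\omega$, and the other the direction of $\hat u-(\hat u\cdot\omega)\omega$.
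\item[(iv)] Two particles that are not white become black.
\end{enumerate}
These rules depend neither on $\lambda$ nor on the future. We claim that for all $\lambda\in\K_T$ and $t_1\le t\le T$,
\begin{equation}\label{inv}
|e_l|\le\epsilon_l\ \text{ if $l$ is white}\ ,\qquad|e_l\wedge d_l|\le\epsilon_l\ \text{ if $l$ is gray}\ .
\end{equation}
In case (i) this is preserved because the reflection is orthogonal, and in case (iv) there is nothing to prove. Suppose
that $l$ collides with a white particle $l'$. Since $\Sigma_T(\lambda)\le2s$, before the collision
$|e_l\wedge\hat u|\le\sqrt{2s}+|e_{l'}|\le2\epsilon$. In case (ii), \eqref{angle} gives $|e_l|\le3N\epsilon$, so both vectors have
length at most $N^2\epsilon$ afterwards. In case (iii), $(e_l,e_{l'})$ is within $3\epsilon$ of a multiple of $(\hat u,0)$.
The reflection sends $(\hat u,0)$ to $(\hat u-(\hat u\cdot\omega)\omega,(\hat u\cdot\omega)\omega)$. This proves \eqref{inv}.

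\smallskip\noindent{\it Step 3: all particles become white.}
Give weight $1$ to gray particles and weight $A\ge4$ to black ones, and let $W_A$ be the total weight. Suppose that at most
$zN$ particles are not white, where $z\ge\ell^{-4}$. Let $l$ be one of them. It collides at rate
$\nu_l\ge\max(|V_l|,\nu_0-1/\ell)$.

Call a partner of $l$ {\em unfavorable} if it is not white, or if $l$ is gray and the angle condition in (ii) fails. In the second
case its velocity is within $\ell/N$ of the line $V_l+\R d_l$. By \eqref{onG} there are at most $2zN$ unfavorable partners. By the
Schwarz inequality, their total rate is at most $\sqrt{2z(|V_l|^2+3)}\le C\sqrt z\,\nu_l$.
A collision with such a partner raises $W_A$ by at most $2A$. Any other collision of $l$ lowers $W_A$ by at least $1-2/A$
times the weight of $l$. Hence the drift of $W_A$ is at most
\begin{equation}\label{drift}
-(\nu_0-1/\ell)\big(1-2/A-CA\sqrt z\big)\,W_A\ ,
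\end{equation}
provided that the middle factor is positive.

We use \eqref{drift} twice, each time stopping if $W_A$ exceeds $zN$. First take $A=4$, and for $z$ a constant so small that
the decay rate is at least $1/2$. Since $W_4(t_1)=o(N)$, the maximal inequality for supermartingales shows that with high
probability we do not stop, and that $W_4(t_1+t_0)\le Ne^{-t_0/4}$.

Then take $A=\ell$ and $z=\ell^{-4}$. The decay rate is now at least $\nu_0-C/\ell$, and the initial weight is at most
$\ell Ne^{-t_0/4}=o(zN)$. Again, with high probability we do not stop. After a further time $t_N$, the expected weight on that event
is at most $C\ell e^{-t_0/4}$. So with high probability all particles are white at time $t_2=t_1+t_0+t_N\le T$.

\smallskip\noindent{\it Step 4: the tolerances stay small.}
A {\em chain} is a sequence of collisions, ordered in time, in which consecutive collisions share a particle.
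On $\G$ each pair collides at rate at most $\ell/N$. The expected number of chains of length $n$ in $[2t_0,T]$ is therefore at
most $N(2\ell^2)^n/n!$. So with high probability there is no chain longer than $\ell^3$, and all tolerances are at most
$N^{1+2\ell^3}s^{1/4}\le1/N$.

By \eqref{inv}, $|e(t_2)|<1$ for every $\lambda\in\K_T$. But $\lambda(t_2)$ is the orthogonal projection of $e(t_2)$ onto the
tangent space at $V(t_2)$. Hence $|\lambda|<1$.
\end{proof}

\subsection{Integration by parts}

\begin{proof}[Proof of Proposition~\ref{cont}]
Fix the number $n\le N^2$ of collisions before time $T$, their times, and the colliding pairs. Then $X=V(T)$ is a smooth function of
$\vv$ and $\omega=(\omega_1,\dots,\omega_n)\in(S^2)^n$. It is a product of $n$ reflections applied to $\vv$, so its first and
second derivatives are bounded by $N^C$. Let $u_c$ be the relative velocity before collision $c$. With respect to a measure that does not
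depend on $\vv$, the history has the density
$$p=\prod_{c=1}^n\frac{2|u_c\cdot\omega_c|}N\ \exp\Big(-\frac1N\int_0^T\sum_{i<j}|V_i(t)-V_j(t)|\dd t\Big)\ .$$
It is Lipschitz in $(\vv,\omega)$, and $|\nabla p|\le N^Cp\,(1+\sum_c|u_c\cdot\omega_c|^{-1})$ where $p>0$. By \eqref{refl},
\begin{equation}\label{graze}
\Ex_\vv\sum_c|u_c\cdot\omega_c|^{-1}\le NT\ .
\end{equation}
Thus the integral of $|\nabla p|$ over all these histories is at most $N^C$.

Let $Y=\partial_\omega X$, and let $\Gamma=YY^*$, an operator on the tangent space at $X$. The derivative of
$\omega\mapsto u-2(u\cdot\omega)\omega$ has singular values $2|u|$ and $2|u\cdot\omega|$. Its range is the plane orthogonal to the new
relative velocity. Therefore
$$\big(\lambda(T),\Gamma\lambda(T)\big)=\sum_c\big|(\partial_{\omega_c}X)^*\lambda(T)\big|^2\ge\min_c|u_c\cdot\omega_c|^2\ \Sigma_T(\lambda)\ .$$
By \eqref{graze} and Lemma~\ref{rigid}, with high probability $n\le N^2$ and $\Gamma\ge s/N^4$.

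Let $\chi\in[0,1]$ be a piecewise linear function of the least eigenvalue of $\Gamma$, equal to $1$ above $s/N^4$ and to $0$ below
$s/(2N^4)$. Set $\chi=0$ if $n>N^2$. Let $\phi$ be smooth with $|\phi|\le1$, and let $\vv$ move along a geodesic with unit velocity $\xi$.
On the support of $\chi$, the vector field $\zeta=Y^*\Gamma^{-1}\partial_\xi X$ on $(S^2)^n$ satisfies
$\partial_\xi[\phi(X)]=\zeta\cdot\nabla_\omega[\phi(X)]$. Integrating by parts in $\omega$,
$$\partial_\xi\,\Ex_\vv[\chi\,\phi(X)]=\int\phi(X)\,\big[\partial_\xi(\chi p)-{\rm div}_\omega(\chi p\,\zeta)\big]\ ,$$
where the integral is over all histories. The quantities $\nabla\chi$, $\zeta$ and $\nabla\zeta$ are bounded by $(N/s)^C$ on the
support of $\chi$. Hence $\Ex_\vv[\chi\phi(X)]$ changes by at most $(N/s)^C\delta=o(1)$ when $\vv$ moves a distance $\delta$. It differs from
$\Ex_\vv\phi(X)$ by $o(1)$. Both bounds are uniform in $\vv$ and $\phi$, and the proposition follows.
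\end{proof}

\section{Spectral gap and entropy production for the collision operator}

\subsection{The linearized operator}

We bound $\E$ from below by a form that is diagonal in the Hermite basis, as the linearized operator for
Maxwellian molecules is.

\begin{proof}[Proof of Theorem~\ref{lin}]
Polynomials are dense in $L^2(\nu M)$, where $\E$ is continuous, so we may assume that $b$ is a polynomial. The variables
$x=(v+w)/\sqrt2$ and $y=(v-w)/\sqrt2$ are independent standard Gaussians. Let $\Nn=-\Delta_y+y\cdot\nabla_y$, and let $J\ge0$ be the squared
angular momentum in $y$. Decompose $\beta=b(v)+b(w)$ into eigenfunctions $\beta_\mu$ of $J$, with eigenvalues $\mu$.
A collision resamples the direction of $y$, so
$$\E(b)=\frac12\sum_{\mu>0}\big(\beta_\mu,\sqrt2\,|y|\,\beta_\mu\big)\ .$$
The angular part of a gradient is no longer than the gradient. Hence $\mu|y|^{-2}\le\Nn$ as forms on the eigenspace $J=\mu$.
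The function $-t^{-1/2}$ is operator monotone, so $|y|\ge(\mu/\Nn)^{1/2}$ there, and
\begin{equation}\label{E0}
\E(b)\ge\frac12\big(\beta,(2J/\Nn)^{1/2}\beta\big)\ ,
\end{equation}
where the operator is taken to be zero on the kernel of $J$.

The form on the right is rotation invariant, and it does not couple Hermite polynomials of different degrees. In degree $m$, each of the
angular momenta $l=m,m-2,\dots$ occurs once. So the form is diagonal, with eigenvalues $\Lambda_{m,l}$. The collision invariants correspond to
$(m,l)=(0,0)$, $(1,1)$ and $(2,0)$. We show that all the other eigenvalues are at least $\sqrt{2/3}$.

Identify a normalized $b$ of type $(m,l)$ with a symmetric unit tensor in $(\mathbb C^3)^{\otimes m}$, again denoted by $b$. Let $S_p$ be the spin one
angular momentum in slot $p$, let $S=\sum_pS_p$, and put $j=l(l+1)$. Then $S_p^2=2$ and $S^2b=jb$, so by symmetry
\begin{equation}\label{spin1}
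m\,(b,S\cdot S_1b)=j\ ,\qquad m(m-1)\,(b,S_1\cdot S_2\,b)=j-2m\ .
\end{equation}
The substitution $v=(x+y)/\sqrt2$ assigns each slot to $x$ or to $y$ with amplitude $1/\sqrt2$. Adding $b(w)$ doubles the terms in
which the set $I$ of $y$-slots has even size, and cancels the others. On the term indexed by $I$, we have $\Nn=|I|$ and
$J=(\sum_{p\in I}S_p)^2$. Therefore
$$\Lambda_{m,l}=\Ex\,(2J/\Nn)^{1/2}\ ,$$
where $\Ex$ denotes the expectation in the state $b$, averaged over the $2^{m-1}$ even subsets $I$.

Let $m\le4$. We keep only the terms with $|I|=2$, which have probability $1/2$ for $m=2$ and $3/4$ for $m=3,4$. For these,
$J\in\{0,6\}$, so $(2J/\Nn)^{1/2}=J/\sqrt6$. By \eqref{spin1}, the mean of $J$ given $|I|=2$ is $4+2(j-2m)/(m(m-1))$. This is $6$ for $(m,l)=(2,2)$,
and at least $8/3$ for $m=3,4$. In all these cases $\Lambda_{m,l}\ge2/\sqrt6=\sqrt{2/3}$.

Let $m\ge5$. Put $\eta_p=1$ for $p\in I$ and $\eta_p=-1$ otherwise. Any four of these signs are independent and uniform. With $k=j+2m$,
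$$4Jb=\Big(k+2\sum_p\eta_p\,S\cdot S_p+2\sum_{p<q}\eta_p\eta_q\,S_p\cdot S_q\Big)b\ ,\qquad2\Nn=m+\sum_p\eta_p\ .$$
Since $b$ is symmetric, two slots have total spin $0$ or $2$, and $m-1$ slots have total spin $l\pm1$. So in the state $b$, the operator $S_1\cdot S_2$ takes
the values $-2$ and $1$, and $S\cdot S_1$ takes the values $-l$ and $l+1$. That is,
$$(S_1\cdot S_2)^2b=(2-S_1\cdot S_2)b\ ,\qquad(S\cdot S_1)^2b=(j+S\cdot S_1)b\ .$$
Using \eqref{spin1} and $2j\le j^2$, we find
$$4\,\Ex J=k\ ,\qquad16\,\Ex J^2=k^2+4m^2+(4m+2)j\le2k^2\ ,\qquad8\,\Ex J\Nn=2m^2+(m+2)j\le k^2/2\ .$$
H\"older's inequality now gives
$$\Lambda_{m,l}\ge\frac{\sqrt2\,(\Ex J)^2}{(\Ex J^2)^{1/2}(\Ex J\Nn)^{1/2}}\ge1\ .\qedhere$$
\end{proof}

\subsection{Entropy production near the Maxwellian}

\begin{proof}[Proof of Theorem~\ref{ep}]
Write $h=h(f)$, which we may assume positive, and $Z=Z(f)\ge1$. Let $\varphi=\sqrt\rho-1$, and let $\|\cdot\|$ be the norm of $L^2(M)$. In this proof, $o(1)$
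denotes a quantity that tends to zero with $Zh$. The constant $a$ is chosen in Step 3. Since $\int_{\{\rho>2\}}f\le Ch$, the Schwarz inequality
gives, for every Borel set $X$,
\begin{equation}\label{UI}
\int_Xe^{a|v|/2}(M+f)\le C\Big(\int_XM\Big)^{1/2}+C(Zh)^{1/2}\ .
\end{equation}

Put $\eta=h^{1/8}$ and $r^2=\frac1{16}\log(1/h)$, and define
$$B=\{|v|\le r\}\ ,\qquad B_1=B\cap\{|\log\rho|\le\eta\}\ ,\qquad B_2=B\cap\{|\log\rho|\le\eta^2\}\ .$$
The set $B\setminus B_2$ has $M$-measure at most $Ch/\eta^4=Ch^{1/2}$, and hence Lebesgue measure at most $Ch^{1/4}$. Also $\int_{B^c}M\le Ch^c$.
For $v\in B$, let
$$\beta(v)=\int|v-w|\,\big\langle\one\{\text{one of $w,v',w'$ is not in }B_2\}\big\rangle M(w)\dd w\ .$$
The event $w\notin B_2$ contributes at most $Ch^c$. By \eqref{kernel}, so does the event that $v'$ or $w'$ is in $B\setminus B_2$.
If $|v|\le r/2$, then $|v'|>r$ forces $|w|>r/2$, which again contributes at most $Ch^c$. If $r/2<|v|\le r$, then by \eqref{unif} the event $|v'|>r$ contributes at most
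$\int|w|^2|v+w|^{-1}M(w)\dd w\le C/r$. The same bounds hold for $w'$. Since $\nu(v)\ge\max(\nu_0,|v|)$, we conclude that
\begin{equation}\label{beta}
\beta=o(1)\qquad\text{and}\qquad\nu-\beta\ge\nu_0-Ch^c\qquad\text{on }B\ .
\end{equation}
Write $P=\rho(v)\rho(w)$ and $P'=\rho(v')\rho(w')$. We bound from below the contributions $\D_1,\D_2,\D_3$ to $\D(f)$ of three disjoint sets of collisions.

\smallskip\noindent{\it Step 1: all four velocities lie in $B_1$.}
Let $b=\one_{B_1}\log\rho$. Since $\Psi(P,P')\ge\min(P,P')\log^2(P/P')$, the symmetries of $\mathfrak m$ give
$$\D_1\ge e^{-2\eta}\Big(\E(b)-4\int\beta\,b^2M\Big)\ .$$
If $\psi$ is one of the five collision invariants, then
$$\Big|\int b\psi M\Big|\le\Big|\int(\rho-1)\psi M\Big|+C\eta\|b\|+\|\varphi\|\Big(2\int_{B_1^c}\psi^2(M+f)\Big)^{1/2}\le\sqrt{q(f)}+o(1)\|\varphi\|\ ,$$
by \eqref{UI}. Hence $\D_1\ge\Lambda\|b\|^2-Cq(f)-o(1)\|\varphi\|^2$. On $B_1$ we have $\Phi(\rho)=(\frac12+o(1))b^2$ and
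$\varphi^2=(\frac14+o(1))b^2$. By Theorem~\ref{lin}, $\Lambda>\nu_0/2$, and so
\begin{equation}\label{D1}
\D_1\ge\int_{B_1}\big(\nu_0\Phi(\rho)+c\varphi^2\big)M-Cq(f)-o(1)\|\varphi\|^2\ .
\end{equation}

\smallskip\noindent{\it Step 2: one velocity lies in $B\setminus B_1$ and the other three in $B_2$.}
The four cases contribute equally. If $v\in B\setminus B_1$, then $|\log\rho(v)|>\eta$, while $\log(P/P')$ differs from $\log\rho(v)$ by at most
$3\eta^2$. The logarithmic derivative of $x(e^x-1)$ is at most $1+2/|x|$ in absolute value. Thus $\Psi(P,P')\ge(1-C\eta)\Psi(\rho(v),1)$. Moreover,
$\Psi(\rho,1)=\Phi(\rho)+\Phi(1,\rho)\ge\Phi(\rho)+\varphi^2$. By \eqref{beta},
\begin{equation}\label{D2}
\D_2\ge(\nu_0-Ch^c)\int_{B\setminus B_1}\big(\Phi(\rho)+\varphi^2\big)M\ .
\end{equation}

\smallskip\noindent{\it Step 3: a fast particle shares its energy with a slow one.}
The third set consists of the collisions with
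$$|v|>r\ ,\qquad w\in B_1\ ,\quad|w|\le1\ ,\qquad|v'|,|w'|\ge|v|/2\ ,\qquad f(v'),f(w')\le1\ .$$
Given $v\notin B$, it has $\mathfrak m$-probability at least an absolute constant $c_0>0$. Indeed, the conditions on $w$ have probability bounded below. Given $w$,
the conditions on $|v'|,|w'|$ have probability at least $1/3$ by \eqref{unif}. The set $\{f>1\}$ has Lebesgue measure at most $1$, so by \eqref{kernel} the
last conditions remove a probability at most $C/r$. On the third set,
$$P'\le\frac1{M(v)M(w)}\le e^{|v|^2}\ .$$

For any $\lambda\ge4$ and any $P,P'>0$,
\begin{equation}\label{elem}
\Phi(P)\le C\lambda\,\Psi(P,P')+C\lambda\,\max(1,P')^{4/\lambda}\,(\sqrt{P'}-1)^2\ .
\end{equation}
If $P\le e^\lambda$, this follows from $\Phi(P)\le C\lambda(\sqrt P-1)^2$. If $P>e^\lambda$ and $P'\le P^{1-1/\lambda}$, then
$\Psi(P,P')\ge P\log P/(2\lambda)$. In the remaining case $P'\ge e^3$, and $\Phi(P)\le\lambda P^{1+1/\lambda}\le\lambda(P')^{1+4/\lambda}$.

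Apply \eqref{elem} with $\lambda=\epsilon|v|$, where $\epsilon\in(0,1)$, and put $a=4(1+4/\epsilon)$. Since $\frac12\le\rho(w)\le2$, we have
$\Phi(\rho(v))\le C\Phi(P)+C\varphi(w)^2$. Also $\sqrt{P'}-1=\varphi(v')+\sqrt{\rho(v')}\,\varphi(w')$. So on the third set, with an absolute constant $C$,
$$\Phi(\rho(v))\le C\epsilon\,|v-w|\,\Psi(P,P')+C\varphi(w)^2+Ce^{a|w'|/2}\varphi(v')^2+Ce^{a|v'|/2}\rho(v')\,\varphi(w')^2\ .$$
Integrate over the third set. There $|v|,|v'|,|w'|>r/2$, and each of the pairs $(v,w)$ and $(v',w')$ has law $M\otimes M$ under $\mathfrak m$. By \eqref{UI},
$$c_0\int_{B^c}\Phi(\rho)M\le4C\epsilon\,\D_3+o(1)\|\varphi\|^2\ .$$
Now fix $\epsilon$, and with it $a$, so that $8C\epsilon\nu_0\le c_0$. Since $\varphi^2\le\Phi(\rho)$,
\begin{equation}\label{D3}
\D_3\ge\nu_0\int_{B^c}\big(\Phi(\rho)+\varphi^2\big)M-o(1)\|\varphi\|^2\ .
\end{equation}

Adding \eqref{D1}, \eqref{D2} and \eqref{D3}, we get
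$$\D(f)\ge(\nu_0-Ch^c)\,h+(c-o(1))\|\varphi\|^2-Cq(f)\ .$$
The middle term is non-negative when $Zh$ is small enough.
\end{proof}

\section{Entropy inequalities on the sphere}

Here we prove Lemma~\ref{sphere}. For \eqref{triples} we use the heat flow argument that Villani \cite{V} gave for Kac's
walk. Triples take the place of pairs because, in three dimensions, binary collisions do not span the tangent space at collinear
configurations.

\begin{proof}[Proof of \eqref{triples}]
By conditioning and rescaling, we may work on $\mathcal S_n$, with $A=\{1,\dots,n\}$ and $\int F=1$. Let $\Delta_S$ be the Laplace--Beltrami operator, and in this proof let
$F_s=e^{s\Delta_S}F$. The Ricci curvature of $\mathcal S_n$ is at least $4/9$. By the logarithmic Sobolev inequality \cite{BE},
\begin{equation}\label{lsi}
H(F)\le C\big(H(F)-H(F_1)\big)=C\int_0^1\!\!\int\frac{|\nabla F_s|^2}{F_s}\dd\sigma\dd s\ .
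\end{equation}
The operator $E_\tau$ is an average over a group of rotations, so it commutes with $\Delta_S$. Let $\nabla_\tau$ be the gradient along the orbits of this
group. Then
$$(\partial_s-\Delta_S)\,\Phi(F_s,E_\tau F_s)=-F_s\Big|\nabla\log\frac{F_s}{E_\tau F_s}\Big|^2\le-\frac{|\nabla_\tau F_s|^2}{F_s}\ .$$
Since $U_\tau$ is the squared length of a projection of rank six, $\Delta_SU_\tau\le12$. Multiplying by $e^{-12s}(1+U_\tau)$ and integrating,
$$\int_0^1\!\!\int U_\tau\frac{|\nabla_\tau F_s|^2}{F_s}\dd\sigma\dd s\le e^{12}\int(1+U_\tau)\,\Phi(F,E_\tau F)\dd\sigma\ .$$
In view of \eqref{lsi}, it remains to show that $\sum_\tau U_\tau|\nabla_\tau F_s|^2\ge\frac12n^2|\nabla F_s|^2$.

Let $\xi=\nabla F_s$, so that $\sum_i\xi_i=0$ and $\sum_iv_i\cdot\xi_i=0$. For a pair $p=\{i,j\}$ write $v_p=v_i-v_j$ and $\xi_p=\xi_i-\xi_j$. Put
$$\Gamma(p,q)=\tfrac12\big(|v_p|^2|\xi_q|^2+|v_q|^2|\xi_p|^2\big)-(v_p\cdot\xi_p)(v_q\cdot\xi_q)\ \ge0\ .$$
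If $v_\tau$ and $\xi_\tau$ are the centered triples, then
$$U_\tau|\nabla_\tau F_s|^2=|v_\tau|^2|\xi_\tau|^2-(v_\tau\cdot\xi_\tau)^2=\frac19\sum_{p,q\subset\tau}\Gamma(p,q)\ .$$
Each couple $(\{i,j\},\{i,k\})$ lies in some triple, and arises from at most two choices of $(i,j,k)$. Therefore
\begin{align*}
18\sum_\tau U_\tau|\nabla_\tau F_s|^2&\ge\sum_{i,j,k}\Gamma(\{i,j\},\{i,k\})\\
&=\sum_i\Big[(n|v_i|^2+|\vv|^2)(n|\xi_i|^2+|\xi|^2)-n^2(v_i\cdot\xi_i)^2\Big]\ \ge\ 3n|\vv|^2|\xi|^2=9n^2|\xi|^2\ .\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of \eqref{pairs}]
We may assume that $\tau=\{1,2,3\}$, $v_1+v_2+v_3=0$, $U_\tau=1$ and $E_\tau F=1$. Let $\sigma$ now be the uniform measure on this
five dimensional sphere, and let $\mathcal R=\sum_{i<j}\int|v_i-v_j|\,\Phi(F,E_{ij}F)\dd\sigma$. We must show that $\int\Phi(F)\dd\sigma\le C\mathcal R$.
By \eqref{gap} for three particles,
\begin{equation}\label{hel}
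\mathcal H:=\int(\sqrt F-1)^2\dd\sigma\le2\,{\rm Var}_\sigma(\sqrt F)\le C\sum_{i<j}\int|v_i-v_j|\big(\sqrt F-\sqrt{E_{ij}F}\big)^2\dd\sigma\le C\mathcal R\ .
\end{equation}
For any constant $C_0$, this controls the integral of $\Phi(F)$ over $\{F\le C_0\}$.

The squared sides of the triangle $v_1v_2v_3$ sum to $3$, so at least two sides have length $1/2$ or more. It is thus enough to treat the part of $\{F>C_0\}$ in
$$X=\{|v_2-v_3|\ge1/2\}\cap\{|v_1-v_3|\ge1/2\}\ .$$
The first condition depends only on $v_1$ and the second only on $v_2$. We claim that for $g_1,g_2\ge0$,
\begin{equation}\label{improve}
\int_X\big(g_1(v_1)g_2(v_2)\big)^{3/5}\dd\sigma\le C\Big(\int g_1(v_1)\dd\sigma\int g_2(v_2)\dd\sigma\Big)^{3/5}\ .
\end{equation}
In the coordinates $x=v_1$, $y=v_2$, we have $U_\tau=2(|x|^2+|y|^2+x\cdot y)$. Let $\alpha,\beta$ be continuous and supported in the unit ball. By the
Hausdorff--Young inequality,
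$$\Big|\iint\alpha(x)\beta(y)\,e^{itU_\tau}\dd x\dd y\Big|\le C\min(1,|t|^{-6/5})\,\|\alpha\|_{5/3}\|\beta\|_{5/3}\ .$$
This is integrable in $t$. Fourier inversion, evaluated at $U_\tau=1$, gives $|\int\alpha(x)\beta(y)\dd\sigma|\le C\|\alpha\|_{5/3}\|\beta\|_{5/3}$, and this
extends to $L^{5/3}$ by density. The Lebesgue density of $v_1$ under $\sigma$ is proportional to $|v_2-v_3|$, and that of $v_2$ to $|v_1-v_3|$. Both are bounded
below on $X$, and \eqref{improve} follows.

Let $f_1(v_1)=E_{23}F$ and $f_2(v_2)=E_{13}F$, and take $C_0$ large. Suppose that $F>C_0$. If $f_i\le F^{9/10}$ for $i=1$ or $i=2$, then
$\Phi(F)\le20\,\Phi(F,f_i)$, and the integral of this over $X$ is at most $C\mathcal R$. Otherwise $f_1,f_2\ge4$ and $\Phi(F)\le F^{27/25}\le(f_1f_2)^{3/5}$.
Apply \eqref{improve} to $g_i=f_i\one\{f_i\ge4\}$. By convexity,
$$\int g_i\dd\sigma\le4\int(\sqrt{f_i}-1)^2\dd\sigma\le4\mathcal H\ .$$
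So this last part contributes at most $C\mathcal H^{6/5}\le C\mathcal H$, because $\mathcal H\le2$. By \eqref{hel}, the proof is complete.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{ACGM} R. Alonso, J. A. Ca\~nizo, I. Gamba and C. Mouhot, A new approach to the creation and propagation of exponential moments in the Boltzmann equation, {\it Comm. Partial Differential Equations} {\bf 38} (2013), 155--169.

\bibitem{BE} D. Bakry and M. \'Emery, Diffusions hypercontractives, {\it S\'eminaire de Probabilit\'es XIX}, Lecture Notes in Math. 1123, Springer, 1985, 177--206.

\bibitem{BM} C. Baranger and C. Mouhot, Explicit spectral gap estimates for the linearized Boltzmann and Landau operators with hard potentials, {\it Rev. Mat. Iberoamericana} {\bf 21} (2005), 819--841.

\bibitem{Bi} J.-M. Bismut, Calcul des variations stochastique et processus de sauts, {\it Z. Wahrsch. Verw. Gebiete} {\bf 63} (1983), 147--235.

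\bibitem{BC} A. V. Bobylev and C. Cercignani, On the rate of entropy production for the Boltzmann equation, {\it J. Stat. Phys.} {\bf 94} (1999), 603--618.

\bibitem{CQS} P. Caputo, M. Quattropani and F. Sau, A universal cutoff phenomenon for mean-field exchange models, arXiv:2506.12816.

\bibitem{CCL03} E. A. Carlen, M. C. Carvalho and M. Loss, Determination of the spectral gap for Kac's master equation and related stochastic evolution, {\it Acta Math.} {\bf 191} (2003), 1--54.

\bibitem{CCL14} E. A. Carlen, M. C. Carvalho and M. Loss, Spectral gap for the Kac model with hard sphere collisions, {\it J. Funct. Anal.} {\bf 266} (2014), 1787--1832; arXiv:1304.5124.

\bibitem{CCL20} E. A. Carlen, M. C. Carvalho and M. Loss, Spectral gaps for reversible Markov processes with chaotic invariant measures: the Kac process with hard sphere collisions in three dimensions, {\it Ann. Probab.} {\bf 48} (2020), 2807--2844; arXiv:1812.03874.

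\bibitem{CO} A. Coja-Oghlan, A. A. Erg\"ur, P. Gao, S. Hetterich and M. Rolvien, The rank of sparse random matrices, {\it Random Structures Algorithms} {\bf 62} (2023), 68--130.

\bibitem{DMV} L. Desvillettes, C. Mouhot and C. Villani, Celebrating Cercignani's conjecture for the Boltzmann equation, {\it Kinet. Relat. Models} {\bf 4} (2011), 277--294.

\bibitem{DS} P. Diaconis and L. Saloff-Coste, Bounds for Kac's master equation, {\it Comm. Math. Phys.} {\bf 209} (2000), 729--755.

\bibitem{Ei} A. Einav, On Villani's conjecture concerning entropy production for the Kac master equation, {\it Kinet. Relat. Models} {\bf 4} (2011), 479--497.

\bibitem{FG} N. Fournier and A. Guillin, On the rate of convergence in Wasserstein distance of the empirical measure, {\it Probab. Theory Related Fields} {\bf 162} (2015), 707--738.

\bibitem{GWX} F. Gao, S. Wang and X. Xia, Villani's conjecture for Kac's walk, arXiv:2609.22675.

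\bibitem{Ho} W. Hoeffding, Probability inequalities for sums of bounded random variables, {\it J. Amer. Statist. Assoc.} {\bf 58} (1963), 13--30.

\bibitem{JM} V. Jain and C. Mizgerd, Total variation cutoff for Kac's walk on the sphere, arXiv:2607.13401.

\bibitem{J01} E. Janvresse, Spectral gap for Kac's model of Boltzmann equation, {\it Ann. Probab.} {\bf 29} (2001), 288--304.

\bibitem{Ji} Y. Jiang, Total variation bound for Kac's random walk, {\it Ann. Appl. Probab.} {\bf 22} (2012), 1712--1727.

\bibitem{K56} M. Kac, Foundations of kinetic theory, {\it Proc. Third Berkeley Symp. Math. Statist. Probab.}, vol. III, Univ. of California Press, 1956, 171--197.

\bibitem{K59} M. Kac, {\it Probability and Related Topics in Physical Sciences}, Interscience, 1959.

\bibitem{La} D. Lacker, Hierarchies, entropy, and quantitative propagation of chaos for mean field diffusions, {\it Probab. Math. Phys.} {\bf 4} (2023), 377--432.

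\bibitem{LY} S. L. Lu and H.-T. Yau, Spectral gap and logarithmic Sobolev inequality for Kawasaki and Glauber dynamics, {\it Comm. Math. Phys.} {\bf 156} (1993), 399--433.

\bibitem{Ma} D. Maslen, The eigenvalues of Kac's master equation, {\it Math. Z.} {\bf 243} (2003), 291--331.

\bibitem{MM} S. Mischler and C. Mouhot, Kac's program in kinetic theory, {\it Invent. Math.} {\bf 193} (2013), 1--147.

\bibitem{No} J. Norris, A consistency estimate for Kac's model of elastic collisions in a dilute gas, {\it Ann. Appl. Probab.} {\bf 26} (2016), 1029--1081.

\bibitem{PS} N. S. Pillai and A. Smith, Kac's walk on $n$-sphere mixes in $n\log n$ steps, {\it Ann. Appl. Probab.} {\bf 27} (2017), 631--650.

\bibitem{PS2} N. S. Pillai and A. Smith, On the mixing time of Kac's walk and other high-dimensional Gibbs samplers with constraints, {\it Ann. Probab.} {\bf 46} (2018), 2345--2399.

\bibitem{RT} P. Raghavendra and N. Tan, Approximating CSPs with global cardinality constraints using SDP hierarchies, {\it Proc. 23rd ACM-SIAM Symposium on Discrete Algorithms}, 2012, 373--387.

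\bibitem{V} C. Villani, Cercignani's conjecture is sometimes true and always almost true, {\it Comm. Math. Phys.} {\bf 234} (2003), 455--490.

\end{thebibliography}

\end{document}
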